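# Smallest singular values of random regular digraphs of fixed degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the adjacency matrix $M$ of a uniformly random $d$-regular directed graph on $n$ vertices, with $d\ge3$ fixed. We regard it as a cavity with chiral symmetry, probed through $N$ contacts placed on random edges. The map that makes these contacts ideal turns a switching of two edges into an orthogonal transformation of the channels, and this symmetry fixes the law of the reaction matrix. With $\alpha=\sqrt{d-1}/d$, we prove three results as $n\to\infty$. (i) The smallest singular values of $M$, multiplied by $\alpha n$, have the hard-edge statistics of a real Gaussian matrix. In particular, $\mathbb P(\alpha n\,s_{\min}>x)\to e^{-x-x^2/2}$. (ii) The corresponding singular vectors have Gaussian entries of full variance. (iii) Randomly sampled blocks of $M^{-1}$ follow a matrix Cauchy law.

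Keywords: random matrix theory, scattering theory, random regular graphs, hard edge

## 1. Introduction

The smallest singular value of a square matrix measures its distance to singularity and controls its condition number. For an $m\times m$ matrix $Y_m$ of independent standard real Gaussians, Edelman [1] proved that

$$
\mathbb P\big(\sqrt m\,s_{\min}(Y_m)>x\big)\longrightarrow e^{-x-x^2/2}. \tag{1}
$$

The same statistics describe the levels closest to zero in chaotic systems with chiral symmetry [2]. Tao and Vu [3] showed that (1) is universal for matrices with independent entries.

Matrices with a bounded number of nonzero entries per row are much less accessible. The basic example is the adjacency matrix of a random $d$-regular digraph. For fixed $d$, even its invertibility was a long-standing conjecture, proved by Huang [4] and Mészáros [5] through arithmetic arguments that give no access to the scale $1/n$. Here we determine the limiting law of the smallest singular values for every fixed $d\ge3$.

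Our approach comes from scattering theory. Following Brouwer [6], Grabsch, Savin and Texier [7] described a cavity with non-ideal contacts as a fractional-linear image of a cavity with ideal ones. They used this map to carry the known law for ideal contacts, where the reaction matrix is Cauchy distributed, over to arbitrary coupling.

We use the map in the opposite direction. The law of our reaction matrix is unknown, but it is unchanged when two edges are switched. Once the contacts are made ideal, a switching becomes a reflection of channel space. Together with the rotations that preserve Gaussian wave functions, it generates a group large enough to force the Cauchy law. The spectrum is then recovered in the limit of many channels.

Section 2 states the results, and Section 3 gives a heuristic picture and reviews earlier work. Section 4 collects resolvent identities, which Section 5 uses to control the resolvent down to the level spacing. Section 6 treats the singular vectors. Section 7 derives the law of the reaction matrix and of the singular values. An entropy argument is deferred to the Appendix.

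## 2. Statement of the main results

Let $M$ be uniform among the $n\times n$ matrices with entries in $\{0,1\}$ and all row and column sums equal to $d$. Everything below also holds if the diagonal is required to vanish. Rows $u$ and columns $v$ are the vertices of a bipartite graph, with an edge $e=(u,v)$ whenever $M_{uv}=1$.

Let $s_1\le\dots\le s_n$ be the singular values. Choose orthogonal families of singular vectors with

$$
M\psi_j=s_j\varphi_j,\qquad M^T\varphi_j=s_j\psi_j,\qquad |\varphi_j|^2=|\psi_j|^2=n,
$$

and set

$$
\alpha=\frac{\sqrt{d-1}}{d},\qquad x_j=\alpha n\,s_j .
$$

**Theorem.** *Fix $d\ge3$, $k\ge1$ and $N\ge2$, and let $n\to\infty$.*

*(i) The vector $(x_1,\dots,x_k)$ converges in law, to the same limit as $\sqrt m\,(s_1(Y_m),\dots,s_k(Y_m))$ for $m\to\infty$. In particular, for $x\ge0$,*

$$
\mathbb P\Big(s_1>\frac{d}{\sqrt{d-1}}\,\frac xn\Big)\longrightarrow e^{-x-x^2/2}. \tag{2}
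$$

*(ii) The empirical law of $(\varphi_j(u),\psi_j(v))_{j\le k}$ over the edges $(u,v)$ converges weakly, in probability, to the standard Gaussian law on $\mathbb R^{2k}$.*

*(iii) Let $e_a=(u_a,v_a)$, $1\le a\le N$, be independent uniform edges. The reaction matrix*

$$
\mathcal K_{ab}=\frac1\alpha\Big[(M^{-1})_{v_au_b}-\frac{\delta_{ab}}d\Big] \tag{3}
$$

*is defined with probability tending to one. It converges in law to $XY^{-1}$, where $X$ and $Y$ are independent $N\times N$ standard Gaussian matrices.*

Since $s_n=d$, the condition number of $M$ divided by $n\sqrt{d-1}$ converges in law to $1/x_1$. The proof does not use [4,5], so it also gives a new proof of invertibility.

## 3. Background and motivations

### 3.1. Heuristic analysis

The graph is locally a $d$-regular tree. At zero energy the Green function of this tree equals $i\alpha$ on the diagonal and $1/d$ on an edge. The first value predicts a density $2\alpha n/\pi$ of singular values near the origin, which explains the scaling of $x_j$. The two values together play the role of the optical data of a contact. They suggest that an entry of $M^{-1}$ on an edge is Cauchy distributed, with centre $1/d$ and width $\alpha$. Definition (3) removes this shift and this scale.

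The picture also shows the main obstacle. A singular vector concentrated on $o(n)$ vertices is invisible to randomly placed contacts, yet a single such vector could change the law of $s_1$. As the energy is pinned at zero, it cannot be discarded by averaging over the spectrum. Section 5 excludes it.

### 3.2. Known results

Universality of (1) was extended to sparse matrices with independent entries and polynomially growing degree by Che and Lopatto [8]. For regular digraphs, Cook [9] proved invertibility when $d$ is at least a constant times $\log^2n$. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef [10] obtained $s_1>n^{-6}$ with probability at least $1-C\log^2d/\sqrt d$ for large $d$. Jain, Sah and Sawhney [11] found the optimal lower bound when $d$ is proportional to $n$. For fixed $d$ we know of no earlier result that identifies the order of $s_1$.

For undirected regular graphs of fixed degree, local laws were proved in [12,13], and a local law for random lifts appears in [14]. Bulk universality for fixed degree has recently been established in [15,16]. Those two results concern the sine process of a symmetric matrix, whereas the hard edge belongs to a different universality class. We use none of the theorems of [12–16].

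Several ideas below have precedents. Combining switchings with a descent through scales is the strategy of [12,13]. Backhausz and Szegedy [17] proved, by entropy and heat flow, that almost eigenvectors of random regular graphs are Gaussian with an undetermined variance in $[0,1]$. The Appendix adapts their method to vector-valued functions on bipartite graphs. Reading small singular values from a sample of the inverse is due to Tao and Vu [3], and is related to the decomposition of Cauchy ensembles in [18]. Chiral scattering matrices are discussed in [19].

## 4. Resolvent representation

### 4.1. General considerations

Give each row and each column $d$ half-edges, and join the two sets by a uniform bijection $\pi$. Let $M_{uv}$ count the edges between $u$ and $v$. Conditioning this *pairing model* on having no multiple edge, and if required no diagonal entry, gives our ensembles. These conditions have probability bounded away from zero [20]. We may therefore prove probability bounds in the pairing model, at the cost of a constant factor.

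A *switching* exchanges the partners of two row half-edges. It preserves the law of $\pi$ if the half-edges are chosen independently of $\pi$.

Two properties hold in our ensembles with probability tending to one.

- **(G1)** The second largest singular value is at most $2\sqrt{d-1}+o(1)$, hence bounded away from $d$ [21].
- **(G2)** For fixed $R$, every ball of radius $R$ contains at most one cycle, and at most $\sqrt n$ such balls contain a cycle. This is the usual first-moment count in the pairing model.

For $0<\eta\le1$ put $\varepsilon=1/(n\eta)$ and

$$
H=\begin{pmatrix}0&M\\M^T&0\end{pmatrix},\qquad
G(\eta)=(H-i\eta)^{-1}=\begin{pmatrix}iP&B^T\\B&iP'\end{pmatrix}.
$$

Here $P=\eta(\eta^2+MM^T)^{-1}$, $P'=\eta(\eta^2+M^TM)^{-1}$ and $B=M^T(\eta^2+MM^T)^{-1}$. For a vertex $w$ and an edge $e=(u,v)$ we write

$$
a_w=\operatorname{Im}G_{ww},\qquad b_e=G_{uv},\qquad \tau_e=(a_u,a_v,b_e).
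$$

The spectral theorem shows that $\eta a_w$ increases and $a_w/\eta$ decreases with $\eta$. We also have

$$
\sum_{e\ni w}b_e=1-\eta a_w,\qquad \sum_{w'}|G_{ww'}|^2=\frac{a_w}\eta,\qquad \sum_{\text{rows}}a_u=\sum_{\text{columns}}a_v. \tag{4}
$$

The second relation is the Ward identity. For a function $f$ on the columns let $\Phi_u(f)=\eta|f|^2+|Mf-\delta_u|^2/\eta$. Completing the square gives

$$
\min\Phi_u=a_u,\qquad \min_{f(v)=t}\Phi_u=a_u+\frac{(t-b_e)^2}{a_v}. \tag{5}
$$

We denote the value for $t=0$ by $a_{u|v}=a_u+b_e^2/a_v$, and define $a_{v|u}$ symmetrically.

Brackets $\langle\cdot\rangle$ denote the average over edges. Let $\mathfrak B_\lambda$ be the box $a_u,a_v\in[1/\lambda,\lambda]$, $|b_e|\le\lambda$, and let $\delta_\lambda$ be the fraction of edges with $\tau_e\notin\mathfrak B_\lambda$. Constants $C,c$ depend only on $d$ and on the box in use.

By the resolvent and Ward identities, $|b_e(\eta)-b_e(2\eta)|^2\le a_u(\eta)a_v(2\eta)/2$. Hence

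$$
\delta_{2\lambda}(\eta)\le\delta_\lambda(2\eta). \tag{6}
$$

If $M'-M$ has bounded rank, then $G'-G$ has bounded rank and norm at most $2/\eta$. Applying Cauchy–Schwarz to each term of its singular value decomposition gives

$$
\langle|\tau'_e-\tau_e|\rangle\le C\varepsilon,\qquad\text{and so}\qquad \delta'_{2\lambda}\le\delta_\lambda+C\varepsilon. \tag{7}
$$

This applies to a bounded number of switchings, and to setting a bounded number of columns to zero.

### 4.2. The tree and the initial scale

Define $\gamma>0$ and $a$ by

$$
\frac1\gamma=\eta+(d-1)\gamma,\qquad \frac1a=\eta+d\gamma=\frac1\gamma+\gamma. \tag{8}
$$

On the tree, $\tau_e=(a,a,a\gamma)$, which tends to $\tau_*=(\alpha,\alpha,1/d)$ as $\eta\to0$. Between the neighbours $i,j$ of a vertex, $\operatorname{Im}G_{ij}=\gamma\delta_{ij}-a\gamma^2$.

At fixed $\eta$, polynomial approximation shows that these values are approached wherever a large ball is a tree. Moreover, under (G2) every vertex has a branch that is a tree to depth $R$, because one cycle involves at most two of its $d\ge3$ branches. A trial function in (5) supported on that branch gives $a_w\le1/(\eta+\gamma)+o_R(1)$, which is less than $d$ for large $R$.

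Put $\lambda_0=4d$. A diagonal argument provides $\eta_0\to0$, with $\eta_0\ge1/\log n$ and $n\eta_0$ a power of two, such that with probability tending to one

$$
\max_w a_w(\eta_0)\le d,\qquad \delta_{\lambda_0}(\eta_0)\le n^{-2/5}. \tag{9}
$$

## 5. The resolvent down to the level spacing

By a *scale* we mean a value of $\eta$ for which $n\eta$ is a power of two.

**Proposition 1.** *There are constants $A,C$ such that, for every sufficiently large fixed power of two $L$, the following holds with probability at least $1-CL^{-1/20}-o(1)$. At all scales $L/n\le\eta<\eta_0$ and for all $A'\ge A$,*

$$
\langle\min(1,|\tau_e-\tau_*|)\rangle\le C(\varepsilon^{1/5}+\eta_0^{1/2}), \tag{10}
$$

$$
\frac1n\sum_w a_w\mathbf 1\{a_w>A'\}\le C\varepsilon\,\big(A'^{-1/10}+\eta_0^{1/2}\big). \tag{11}
$$

### 5.1. Large values

**Lemma 2.** *For each $\lambda$ there are $A\ge d$ and $C$ such that, for $\varepsilon\le\theta\le1$,*

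$$
\mathbb E\big[\mathbf 1\{\delta_\lambda\le\theta\}\,\langle\mathbf 1\{a_{u|v}>A\}\rangle\big]\le C(\theta^2+\varepsilon), \tag{12}
$$

$$
\mathbb E\big[\mathbf 1\{\delta_\lambda\le\theta\}\,\langle\mathbf 1\{a_u>A\}\rangle\big]\le C(\theta^3+\theta\varepsilon+1/n). \tag{13}
$$

*The same bounds hold with rows and columns exchanged.*

*Proof.* Take $m=2$ for (12) and $m=3$ for (13). Let $o$ be a uniform row and $Z$ its set of neighbours. Switch $m$ randomly chosen half-edges of $o$ with $m$ independent uniform edges $e_i=(u_i,v_i)$, doing nothing if two of the half-edges involved coincide. For (12), let $v$ be the endpoint of a further half-edge of $o$.

The new matrix $\widetilde M$ has the law of $M$. By (7), $\tilde\delta_\lambda\le\theta$ implies $\delta_{2\lambda}\le C\theta$. We fix $o$ and a matrix $M$ with the latter property, and estimate probabilities over the $e_i$.

Outside an event of probability $O(1/n)$, the $v_i$ are distinct and lie outside $Z$. Let $G^\circ$ be the resolvent with the columns in $Z$ set to zero. Let $G^i$ be the resolvent with the columns $v_j$, $j\ne i$, set to zero as well. If $f$ vanishes on all these columns and $f(v_i)=1$, then

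$$
\widetilde Mf-\delta_o=Mf-\delta_{u_i}.
$$

By (5), the quantity to be bounded, $\tilde a_{o|v}$ or $\tilde a_o$, is therefore at most

$$
a_{u_i}+(1-b_{e_i})^2/a_{v_i}\quad\text{evaluated with }G^i,\qquad\text{for each }i. \tag{14}
$$

Call $e_i$ *irregular* if its triple for $G^\circ$ lies outside $\mathfrak B_{4\lambda}$. By (7) these events are independent with probability $O(\theta)$. Call $e_i$ *disturbed* if its triples for $G^\circ$ and $G^i$ differ by more than $1/(8\lambda)$. Again by (7), this has probability $O(\varepsilon)$ conditionally on the other edges.

An edge that is neither irregular nor disturbed makes (14) smaller than a constant $A$. It remains to bound the probability that every $e_i$ is irregular or disturbed. For $m=2$ this is $O(\theta^2+\varepsilon)$. For $m=3$ there are three cases.

1. All three edges are irregular. This has probability $O(\theta^3)$.
2. One edge is irregular and another is disturbed. This has probability $O(\theta\varepsilon)$.
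3. All three are regular and disturbed. By the Schur complement formula, some entry of $G^\circ$ between two different edges must then exceed a constant $c$. For a given regular pair this has probability $O(\varepsilon)$, by the Ward identity. The third edge is disturbed with conditional probability $O(\varepsilon)$, which gives $O(\varepsilon^2)$.

Since $1/n\le\varepsilon\le\theta$, both bounds follow. ∎

Suppose that $a_{u|v},a_{v|u}\le A$ on an edge $e$ and on all adjacent edges. At either endpoint $w$ of $e$ we then have $a_w\le A$, and $b_{e'}^2\le Aa_w$ for every $e'\ni w$. The first relation in (4) gives $1\le a_w+d\sqrt{Aa_w}$. Thus

$$
\tau_e\in\mathfrak B_{\lambda_1}\quad\text{for a constant }\lambda_1=\lambda_1(A,d). \tag{15}
$$

### 5.2. An approximate identity on edges

Put $r_e=\min\big(1,|a_ua_v-b_e(1-b_e)|\big)$, which vanishes on a tree.

**Lemma 3.** *For $\varepsilon\le\theta\le1$, we have $\mathbb E[\mathbf 1\{\delta_\lambda\le\theta\}\langle r_e\rangle]\le C(\theta+\sqrt\varepsilon)$.*

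*Proof.* Take two independent uniform edges $e_1,e_2$. Their four endpoints are distinct with probability $1-O(1/n)$. Let $\mathbf G$ be the block of $G$ on these vertices, and let $\omega$ be the largest modulus of an entry between the two edges. On the event that both triples lie in a fixed box, the Ward identity bounds the contribution of $\omega$ to any expectation by $C\sqrt\varepsilon$. On that event, for small $\omega$, inversion of the two diagonal blocks gives

$$
(\mathbf G^{-1})_{u_1v_2}=O(\omega),\qquad
(\mathbf G^{-1})_{u_1v_1}-1=\frac{b_{e_1}(1-b_{e_1})-a_{u_1}a_{v_1}}{a_{u_1}a_{v_1}+b_{e_1}^2}+O(\omega). \tag{16}
$$

Now switch the two edges, so that $e_1$ becomes $(u_1,v_2)$. By the Schur complement formula, $\mathbf G^{-1}$ changes by $\widetilde H-H$. Its $(u_1,v_2)$ entry therefore increases by one. Invariance of the law and (7) give

$$
\mathbb E\big[\mathbf 1\{\delta_\lambda\le\theta\}\min(1,|(\mathbf G^{-1})_{u_1v_1}-1|)\big]
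\le\mathbb E\big[\mathbf 1\{\delta_{2\lambda}\le C\theta\}\min(1,|(\mathbf G^{-1})_{u_1v_2}|)\big]+\frac Cn.
$$

The first formula in (16) bounds the right side by $C(\theta+\sqrt\varepsilon)$. The second formula then proves the lemma. ∎

### 5.3. Stability

**Lemma 4.** *Assume (G1) and $\delta_\lambda+\langle r_e\rangle\le\zeta$. There is a triple $\bar\tau$, in a box depending only on $\lambda$ and $d$, such that $\langle\min(1,|\tau_e-\bar\tau|^2)\rangle\le C\zeta$.*

*Proof.* Call $e$ good if $\tau_e\in\mathfrak B_\lambda$ and $r_e\le1/(2\lambda^2)$. Then $b_e(1-b_e)\ge1/(2\lambda^2)$. All but a fraction $C\zeta$ of the edges are good. Set $X_e=b_e/a_v$ and $Y_e=b_e/a_u$ on good edges, and $X_e=Y_e=\gamma$ on the others. All these numbers lie in $[c,C]$.

If every edge at $u$ is good, (4) gives $1/a_u=\eta+\sum_{e\ni u}Y_e$, and $1/X_e=1/a_u-Y_e+O(r_e)$. The same holds at columns. Consequently

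$$
\frac1{X_e}=\eta+\sum_{e'\ni u,\,e'\ne e}Y_{e'}+\text{error},\qquad
\frac1{Y_e}=\eta+\sum_{e'\ni v,\,e'\ne e}X_{e'}+\text{error}, \tag{17}
$$

with bounded errors of mean modulus $O(\zeta)$.

For $d-1$ positive numbers $Y_i$, expansion of the product and (8) give

$$
\Big(\eta+\sum_iY_i\Big)\Big(\eta+\sum_i\frac{\gamma^2}{Y_i}\Big)\ge\frac1{\gamma^2}+\gamma^2\sum_{i<j}\frac{(Y_i-Y_j)^2}{Y_iY_j}. \tag{18}
$$

Let $V$ be the mean of $(Y_e-Y_{e'})^2$ over pairs sharing a row, plus the mean of $(X_e-X_{e'})^2$ over pairs sharing a column. Put

$$
q=(d-1)\gamma^2=1-\eta\gamma,\qquad S=\frac{\langle X+Y\rangle}\gamma-2,\qquad S'=\gamma\Big\langle\frac1X+\frac1Y\Big\rangle-2 .
$$

Averaging (17) gives $S'=qS+O(\zeta)$. Inverting (17), using (18) and averaging gives $S\le qS'-cV+O(\zeta)$. Here $d-1\ge2$ ensures that every pair of edges at a vertex occurs. Hence

$$
cV\le-(1-q^2)S+O(\zeta).
$$

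Since $t+1/t\ge2$, we have $S+S'\ge0$, so $S\ge-O(\zeta)$. Thus $V=O(\zeta)$.

By (17), the mean squared differences of $X$ at rows and of $Y$ at columns are also $O(\zeta)$. The spectral gap (G1) then shows that $X$ and $Y$ have variance $O(\zeta)$ over the edges. Where all neighbouring edges are good, $\tau_e$ is a Lipschitz function of the nearby $X$ and $Y$. The claim follows. ∎

### 5.4. Proof of Proposition 1

Take $A$ from Lemma 2 for the box $\mathfrak B_{2\lambda_0}$, and $\lambda_1$ from (15). We descend through the scales and maintain the bound

$$
\delta_{\lambda_0}(\eta)\le\varepsilon^{2/5}. \tag{19}
$$

It holds at $\eta_0$ by (9). If it holds at $2\eta$, then $\delta_{2\lambda_0}(\eta)\le\varepsilon^{2/5}$ by (6). Lemma 2, (15) and Markov's inequality give

$$
\delta_{\lambda_1}(\eta)\le\varepsilon^{1/2},\qquad
\frac1n\#\{w:a_w(\eta)>A\}\le\varepsilon^{11/10}+\frac1{n\sqrt\eta}, \tag{20}
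$$

outside an event of probability $C(\varepsilon^{1/10}+\sqrt\eta)$. Lemma 3 then gives $\langle r_e\rangle\le\varepsilon^{9/20}$, outside an event of probability $C\varepsilon^{1/20}$. These probabilities sum over all scales to $C(L^{-1/20}+\sqrt{\eta_0})$, and we discard the corresponding events.

Suppose $a_w(\eta)>A'\ge A$. Let $\eta'$ be the largest scale in $[\eta,\eta_0]$ with $a_w(\eta')>A$. By (9), $\eta'<\eta_0$, and monotonicity gives $a_w(\eta)\le2A\eta'/\eta$. Applying (20) at each such $\eta'$, we obtain

$$
\frac1n\sum_wa_w\mathbf 1\{a_w>A'\}\le2A\varepsilon\sum_{A'\eta/(2A)\le\eta'<\eta_0}\big[(n\eta')^{-1/10}+\sqrt{\eta'}\big].
$$

This proves (11) at scale $\eta$.

Lemma 4 applies with $\zeta=2\varepsilon^{9/20}$. Write $\bar\tau=(\bar a,\bar a',\bar b)$. The first relation in (4) and the bound on $\langle r_e\rangle$ give

$$
\bar b=1/d+O(\eta+\sqrt\zeta),\qquad \bar a\bar a'=\bar b(1-\bar b)+O(\sqrt\zeta).
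$$

The last relation in (4), with large values controlled by (11), gives $\bar a-\bar a'=O(\sqrt\zeta)$. Therefore $\bar\tau=\tau_*+O(\eta+\sqrt\zeta)$, and (10) follows.

For large $L$ and $n$, the point $\bar\tau$ lies at a fixed distance from the complement of $\mathfrak B_{\lambda_0}$. Hence $\delta_{\lambda_0}(\eta)\le C\varepsilon^{9/20}\le\varepsilon^{2/5}$. This is (19), and the induction is complete. ∎

## 6. Distribution of the singular vectors

On the event of Proposition 1, for $L$ and $n$ large, all its scales satisfy

$$
\frac\alpha2\le\frac1n\sum_ua_u=\frac1n\sum_j\frac\eta{s_j^2+\eta^2}\le C .
$$

The upper bound shows that at most $Cn\eta$ singular values lie below $\eta$. Summing over scales, and using $n\eta_0^2\to\infty$ for the remaining singular values, gives

$$
\sum_{x_j>R}x_j^{-2}\le\frac CR+o(1)\qquad(R\ge L). \tag{21}
$$

The lower bound at $\eta=L/n$, combined with (21), places at least $cL$ of the $x_j$ below $CL$. As $L$ is arbitrary, every $x_k$ is tight.

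The next statement is proved in the Appendix.

**Proposition 5.** *For each $k$ and $\kappa>0$ there is $\sigma>0$ such that the following holds with probability tending to one. Let $F$ be any $\mathbb R^k$-valued function on the vertices with $|F|^2\le2kn$ and $|HF|^2\le\sigma n$. Then the empirical law of $(F_u,F_v)$ over the edges is within Prokhorov distance $\kappa$ of a product of two centred, possibly degenerate, Gaussian laws.*

Apply this with $F=(\varphi_j)_{j\le k}$ on rows and $F=(\psi_j)_{j\le k}$ on columns. At $\eta=L/n$ the spectral theorem gives

$$
\varphi_j(u)^2\le\frac{n^2s_j^2+L^2}{L}\,a_u,
$$

and likewise for $\psi_j$. By (11), these squares are asymptotically uniformly integrable on events of probability arbitrarily close to one. Second moments therefore pass to the limit, and orthogonality makes both limiting covariances equal to the identity. This proves part (ii) of the Theorem.

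## 7. Distribution of the reaction matrix

### 7.1. Pole expansion

Pass to a subsequence along which $(x_j)_{j\ge1}$ converges in law, and keep the notation $x_j$ for the limit. By (21), $\sum_{x_j>1}x_j^{-2}<\infty$ almost surely. By part (ii), the sampled vectors

$$
\mathbf h_j=(\varphi_j(u_a))_{a\le N},\qquad \mathbf g_j=(\psi_j(v_a))_{a\le N}
$$

converge jointly to independent standard Gaussian vectors, independent of the $x_j$.

Write $P(t),P'(t),B(t)$ for the $N\times N$ blocks on the contacts at $\eta=t/(\alpha n)$. For finite $n$,

$$
P(t)=\alpha\sum_j\frac{t\,\mathbf h_j\mathbf h_j^T}{x_j^2+t^2},\qquad
P'(t)=\alpha\sum_j\frac{t\,\mathbf g_j\mathbf g_j^T}{x_j^2+t^2},\qquad
B(t)=\alpha\sum_j\frac{x_j\,\mathbf g_j\mathbf h_j^T}{x_j^2+t^2}.
$$

Given $M$, each of $|\mathbf g_j|^2$ and $|\mathbf h_j|^2$ has mean $N$. So (21) allows us to pass to the limit in the first two sums. It also applies to $B(t)-B(T)$, whose coefficients are $O(x_j^{-3})$.

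By (10) for the diagonal entries and the Ward identity for the others, $B(T)-\mathbf 1/d$ tends to zero in probability when first $n\to\infty$ and then $T\to\infty$ along scales. Consequently, jointly in law with the other quantities,

$$
B(t)\longrightarrow\frac{\mathbf 1}d+\alpha\sum_j\frac{x_j\,\mathbf g_j\mathbf h_j^T}{x_j^2+t^2}. \tag{22}
$$

Given the $x_j$, this series converges in mean square, and it tends to zero as $t\to\infty$.

### 7.2. Absence of zero modes

Switch the contacts $e_1$ and $e_2$, so that

$$
\widetilde M=M-(\delta_{u_1}-\delta_{u_2})(\delta_{v_1}-\delta_{v_2})^T,\qquad \tilde e_1=(u_1,v_2),\qquad \tilde e_2=(u_2,v_1).
$$

With probability $1-O(1/n)$, the $2N$ endpoints are distinct and $\widetilde M$ belongs to our ensemble. On this event the operation is a measure-preserving involution of $(M,e_1,\dots,e_N)$.

Let $\mathbf n=(1,-1,0,\dots,0)/\sqrt2$. The determinant formula for a perturbation of rank two gives

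$$
D(t)=\frac{\det(\widetilde H-i\eta)}{\det(H-i\eta)}=\big(1-2\,\mathbf n^TB(t)\mathbf n\big)^2+4\,\big(\mathbf n^TP(t)\mathbf n\big)\big(\mathbf n^TP'(t)\mathbf n\big).
$$

The involution exchanges $D(t)$ and $1/D(t)$. In the limit $n\to\infty$, the law of $\log D(t)$ is therefore symmetric for every $t>0$.

Now let $t\to0$ in the limiting model. On $\{x_1=0\}$ we have

$$
D(t)\ge4\alpha^2(\mathbf n\cdot\mathbf h_1)^2(\mathbf n\cdot\mathbf g_1)^2/t^2\to\infty .
$$

On $\{x_1>0\}$, $D(t)$ converges in probability to $(1-2\mathbf n^TB(0)\mathbf n)^2$. This is almost surely nonzero, since $\mathbf n^TB(0)\mathbf n$ is a nondegenerate Gaussian given the $x_j$ and $\mathbf h_j$.

Thus $\log D(t)$ cannot escape to $-\infty$. By symmetry it cannot escape to $+\infty$, so $x_1>0$ almost surely. It follows that $M$ is invertible with probability tending to one, and that the argument for (22) applies at $t=0$. The reaction matrix (3) converges in law to

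$$
\mathcal K=\sum_j\frac{\mathbf g_j\mathbf h_j^T}{x_j}. \tag{23}
$$

### 7.3. Mapping to ideal contacts

For a source $\mathbf p\in\mathbb R^N$, solve $M\psi=\sum_ap_a\delta_{u_a}$ and record the response $\mathbf q=(\psi(v_a))_a$. The passage to ideal contacts is the change of variables

$$
\mathbf q=\mathbf p/d+\alpha\mathbf k,\qquad\text{so that}\qquad \mathbf k=\mathcal K\mathbf p .
$$

Let $\Lambda=\{(\mathbf p,\mathcal K\mathbf p)\}\subset\mathbb R^{2N}$. The reflection in this subspace is the scattering matrix of the chiral cavity.

The same $\psi$ solves the switched problem, with

$$
\tilde{\mathbf p}=\mathbf p-2(\mathbf n\cdot\mathbf q)\,\mathbf n,\qquad \tilde{\mathbf q}=\mathbf q-2(\mathbf n\cdot\mathbf q)\,\mathbf n .
$$

Components orthogonal to $\mathbf n$ are unchanged. Using $\alpha^2=(d-1)/d^2$, the components along $\mathbf n$ transform as

$$
\begin{pmatrix}\tilde p\\ \tilde k\end{pmatrix}=
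\begin{pmatrix}1-2/d&-2\alpha\\-2\alpha&-(1-2/d)\end{pmatrix}
\begin{pmatrix}p\\k\end{pmatrix}. \tag{24}
$$

This matrix is orthogonal, because $(1-2/d)^2+4\alpha^2=1$. A switching thus acts as a barrier of transmission $4(d-1)/d^2$ in a single channel. We have $\widetilde\Lambda=U\Lambda$ for a fixed $U\in O(2N)$, and the limiting law of $\Lambda$ is invariant under $U$.

By (23), that law is also invariant under $O(N)\times O(N)$, acting separately on $\mathbf p$ and $\mathbf k$. Let $\mathfrak g$ be the Lie algebra of the closed subgroup of $O(2N)$ preserving it. Then $\mathfrak g\supset\mathfrak{so}(N)\oplus\mathfrak{so}(N)$.

Put $\mathsf e=(\mathbf n,0)$, $\mathsf f=(0,\mathbf n)$ and $\mathsf e'=(\mathbf n',0)$, where $\mathbf n'$ is a unit vector orthogonal to $\mathbf n$. Conjugating $\mathsf e\wedge\mathsf e'$ by $U$ gives $\big((1-2/d)\mathsf e-2\alpha\mathsf f\big)\wedge\mathsf e'$. Hence $\mathsf f\wedge\mathsf e'\in\mathfrak g$. Its conjugates under $O(N)\times O(N)$ span all generators that mix the two spaces, so $\mathfrak g=\mathfrak{so}(2N)$.

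The subspace $\Lambda$ is therefore uniform on the Grassmannian. It has the law of the column span of $\binom YX$ with $X,Y$ standard Gaussian, which means

$$
\mathcal K\overset{\text{law}}=XY^{-1}. \tag{25}
$$

This does not depend on the subsequence, and part (iii) is proved.

### 7.4. Limit of many channels

The law of $(x_j)$ in (23) does not depend on $N$, so we may let $N\to\infty$. Given the $x_j$, the terms with $j>J$ in $\mathcal K/N$ have mean squared Hilbert–Schmidt norm $\sum_{j>J}x_j^{-2}$. For fixed $J$, the families $\mathbf g_j/\sqrt N$ and $\mathbf h_j/\sqrt N$, $j\le J$, become orthonormal. By Weyl's inequality, the $k$ largest singular values of $\mathcal K/N$ converge in probability to $1/x_1,\dots,1/x_k$.

The same reasoning applies to the right side of (25). With $y_j=\sqrt N s_j(Y)$, the singular value decomposition of $Y$ gives

$$
\frac{XY^{-1}}N=\sum_j\frac1{y_j}\,\frac{\mathbf g'_j}{\sqrt N}\,\mathbf u_j^T .
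$$

The $\mathbf u_j$ are orthonormal, and the $\mathbf g'_j$ are standard Gaussian vectors independent of each other and of $Y$.

Let $Y'$ be $Y$ with $J\ge2$ columns removed. Interlacing and the mean of the inverse Wishart matrix give

$$
\mathbb E\sum_{j>J}y_j^{-2}\le\frac1N\,\mathbb E\operatorname{tr}(Y'^TY')^{-1}\le\frac1{J-1}.
$$

Also, $1/y_1$ is tight by (1). So the $k$ largest singular values of $XY^{-1}/N$ differ from $1/y_1,\dots,1/y_k$ by $o(1)$ in probability.

By (25), $(y_1,\dots,y_k)$ converges in law to $(x_1,\dots,x_k)$. This identifies every subsequential limit and proves part (i). Formula (2) follows from (1). ∎

## 8. Conclusion

We have shown that a random regular digraph of any fixed degree $d\ge3$ has the hard-edge statistics of a real Gaussian matrix, with the degree entering only through the factor $\sqrt{d-1}/d$. The law is fixed by a symmetry: for ideal contacts, a switching is the reflection (24). The restriction on $d$ is necessary, since for $d=2$ the matrix is singular with probability tending to one.

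The argument gives no rate of convergence, because Proposition 5 rests on compactness. It also leaves open the shifted matrices $M-z$ and the size of the singularity probability.

## Appendix. Proof of Proposition 5

### A.1. Reduction to a limiting law

A *star* consists of a vertex, labelled $0$, and its $d$ neighbours in uniformly random order. Suppose the proposition fails for some $\kappa$.

The empirical laws of $F$ on stars have bounded second moments, so they range over a compact set. Take $\sigma=1/m$, cover this set by finitely many balls of radius $1/m$, and choose $n=n_m$ large. After passing to a subsequence we obtain sets $\Omega$ of pairings, and a function $F$ for each pairing in $\Omega$, such that:

- $|\Omega|\ge(dn)!/n$;
- the graphs are locally tree-like, uniformly on $\Omega$;
- the laws of $F$ on stars centred at rows, and on stars centred at columns, converge uniformly on $\Omega$.

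The two limits have finite second moments and a common edge marginal. Their leaves are exchangeable and satisfy $\sum_{i=1}^dF_i=0$, so they are centred. By assumption, the edge marginal is not a product of centred Gaussian laws. We shall show that it is one.

### A.2. An entropy inequality

Fix $\eta>0$ and take $\pi$ uniform on $\Omega$. Given $\pi$, let $\xi$ consist of $k$ independent centred Gaussian fields with covariance $\operatorname{Im}G(\eta)$, and put $\Xi=F+\xi$.

This covariance has norm at most $1/\eta$. By the Gaussian Poincaré inequality, empirical averages of Lipschitz local functions of $\Xi$ concentrate. The empirical star laws of $\Xi$ therefore converge in probability. In the limit, $\xi$ is the tree field and is independent of $F$. By Section 4.2, its inverse covariances on a star and on an edge are

$$
Q_\star(f)=\frac{|f_0|^2}a+\frac1\gamma\sum_{i=1}^d|f_i|^2+\frac1\eta\Big|\sum_{i=1}^df_i\Big|^2,\qquad
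Q_e(f)=\frac{|f_u|^2+|f_v|^2}a. \tag{A1}
$$

Write $\mathsf H$ and $h$ for discrete and differential entropy. Round $\Xi$ to a grid of mesh $\rho$, obtaining $[\Xi]$. Label each vertex by the rounded values on its star, listed in the order of its half-edges, and let $\ell$ be the collection of labels. Then

$$
\mathsf H(\pi)+\mathsf H([\Xi]\mid\pi)=\mathsf H(\ell)+\mathsf H(\pi\mid\ell).
$$

Let $\mathsf H_r,\mathsf H_c,\mathsf H_e$ be the entropies of the rounded limiting laws on row stars, column stars and edges. We bound the four terms.

1. $\mathsf H(\pi)\ge\log(dn)!-o(n)$.
2. $\mathsf H([\Xi]\mid\pi)\ge h(\xi\mid\pi)-2nk\log\rho$, since $F$ is a function of $\pi$.
3. $\mathsf H(\ell)\le n(\mathsf H_r+\mathsf H_c)+o(n)$, by subadditivity and concavity. The entropies converge because second moments are bounded.
4. $\mathsf H(\pi\mid\ell)\le\log(dn)!-dn\,\mathsf H_e+o(n)$.

For the last bound, note that $\ell$ assigns to each half-edge the rounded values at the two ends of its edge, and $\pi$ must respect these values. If the value $y$ occurs on $N_y$ edges, there are $\prod_yN_y!$ such bijections. Merging all but finitely many values only increases this number. Stirling's formula applies to the merged alphabet, which is then refined.

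Let $n\to\infty$ and then $\rho\to0$. The terms in $\log\rho$ cancel, as $2(d+1)k-2dk=2k$. We obtain

$$
\lim\frac1nh(\xi\mid\pi)\le h(\Xi_r)+h(\Xi_c)-d\,h(\Xi_e). \tag{A2}
$$

There is equality when $F=0$. Indeed, if $\mu$ is the spectral measure of the tree, the left side and the right side for $F=0$ are

$$
k\Big[\log(2\pi e\eta)-\int\log(E^2+\eta^2)\,\mu(dE)\Big]
\quad\text{and}\quad
k\big[\log(2\pi e\eta)-2\log(\eta+d\gamma)+d\log(1+\gamma^2)\big].
$$

By (8), both the integral and $2\log(\eta+d\gamma)-d\log(1+\gamma^2)$ have $\eta$-derivative $2a$. Both equal $2\log\eta+o(1)$ at infinity, so they coincide.

Subtracting this equality from (A2) gives

$$
I_r+I_c\ge d\,I_e, \tag{A3}
$$

where $I$ is the mutual information between $F$ and $F+\xi$ on the indicated star or edge.

### A.3. Only Gaussian laws satisfy the inequality

We use the following formula of Guo, Shamai and Verdú [22]. If $F$ is square integrable and $\xi$ is independent Gaussian noise with inverse covariance $Q$, then

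$$
I(F;F+\xi)=\frac12\int_0^1\mathbb E\,Q\big(F-\mathbb E[F\mid\sqrt sF+\xi]\big)\,ds .
$$

Let $m_u,m_v$ be the mean squared errors in estimating $F_u,F_v$ from the observation on an edge. Let $m_u^r,m_v^r$ and $m_u^c,m_v^c$ be the errors when the whole row star or column star is observed.

The last term of $Q_\star$ vanishes on the estimation error, because the leaves of $F$ sum to zero. Using $d/a=1/a+d/\gamma-\eta$, inequality (A3) becomes

$$
\int_0^1\Big[\frac{(m_u-m_u^r)+(m_v-m_v^c)}a+\frac d\gamma\big((m_v-m_v^r)+(m_u-m_u^c)\big)\Big]ds\le\eta\int_0^1(m_u+m_v)\,ds\le2k\eta. \tag{A4}
$$

All four differences are nonnegative, since a star contains its edges.

Let $W_0\subset\mathbb R^d$ be the space of vectors with zero sum, and put $W=\mathbb R^k\oplus(W_0\otimes\mathbb R^k)$. On a star, the component of the observation orthogonal to $W$ is independent noise and may be discarded. On $W$ the noise variances are $a$ for the centre and $\gamma$ for the leaves, and both have positive limits as $\eta\to0$. The errors depend continuously on these variances, by Bayes' formula and uniform integrability of squared conditional means.

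Fatou's lemma applied to (A4) thus yields some $s>0$ for which all four differences vanish in the limit $\eta\to0$. In this limit $a=\gamma(d-1)/d$, so the edge observation is a coordinate projection of the observation in $W$. Equality of the errors then means that the star and edge estimators coincide.

Rescale the two summands of $W$ so that the noise is standard, and let $\varrho$ be the smooth positive density of the observation $y$. Then

$$
\sqrt s\,\mathbb E[F\mid y]=y+\nabla\log\varrho(y).
$$

Let $\mathbf m_i$ be the projection of the $i$th basis vector on $W_0$. The $i$th edge observes the subspace $W_i=\mathbb R^k\oplus(\mathbf m_i\otimes\mathbb R^k)$. We have shown that the $W_i$ component of $\nabla\log\varrho$ depends only on the $W_i$ component of $y$. The Hessian of $\log\varrho$ therefore preserves each $W_i$.

Since $d\ge3$, the $\mathbf m_i$ are pairwise nonparallel, so $W_1\cap W_2=\mathbb R^k$. The Hessian thus preserves the centre $\mathbb R^k$ and each space $\mathbf m_i\otimes\mathbb R^k$, on which it acts by a symmetric $k\times k$ matrix $T_i$. Its symmetry and $\mathbf m_i\cdot\mathbf m_j=-1/d\ne0$ force all the $T_i$ to be equal to one matrix $T$.

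Hence $\log\varrho$ is the sum of a function of the centre and a function of the leaves, and the latter has Hessian $\mathbf 1\otimes T$. As $\dim W_0\ge2$, symmetry of third derivatives makes $T$ constant. The observed leaves are therefore Gaussian and independent of the observed centre. Dividing characteristic functions by that of the noise gives the same conclusion for $F$.

Row stars show that $F_v$ is Gaussian and independent of $F_u$. Column stars show that $F_u$ is Gaussian. Both are centred, which contradicts Section A.1. ∎
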